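\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{problem}{Problem}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Capa}{Cap}

\begin{document}

\title[Radial symmetry for the complex Monge--Amp\`ere equation]{Radial symmetry and sharp inequalities for the complex Monge--Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A classical theorem of Gidas, Ni, and Nirenberg \cite{GNN} says that positive solutions of semilinear Dirichlet problems in a ball are radial. Together with Schwarz symmetrization, it reduces many sharp inequalities to questions in one variable. Neither tool is available for the complex Monge--Amp\`ere operator in dimension $n \geq 2$. This operator is not invariant under reflection in a real hyperplane, and the symmetrization of a plurisubharmonic function need not be plurisubharmonic.

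Let $\BB$ be the unit ball in $\mathbb{C}^n$, and let $dV$ and $dS$ be the Euclidean measures on $\BB$ and $\partial \BB$, normalized to have total mass $1$. We put $dd^c = \frac{i}{2\pi} \partial \bar\partial$, so that $(dd^c u)^n = \det(u_{i\bar j}) \, dV$. Let $\PP$ be the set of functions $u \in C^\infty(\overline{\BB})$ such that $u = 0$ on $\partial \BB$ and $(u_{i\bar j}) > 0$ on $\overline{\BB}$. The energy of $u$ is
\[E(u) = \int_{\BB} (-u) \, (dd^c u)^n.\]
It is defined more generally on Cegrell's class $\mathcal{E}_1(\BB)$ of plurisubharmonic functions with zero boundary values and finite energy \cite{Cegrell}.

The basic examples are the Fubini--Study potentials
\[u_\varepsilon = (n+1) \log \frac{\varepsilon + |z|^2}{\varepsilon + 1}, \qquad \varepsilon > 0.\]
They solve the K\"ahler--Einstein equation
\begin{equation}
\label{KE}
(dd^c u)^n = M \, \frac{e^{-u} \, dV}{\int_{\BB} e^{-u} \, dV}
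\end{equation}
with $M = (\frac{n+1}{1+\varepsilon})^n$. For $n=1$, there are no other solutions, and these functions determine the best constants in the Moser--Trudinger inequality. In higher dimensions, this leads to the following questions.

\begin{problem}[R.~Berman, B.~Berndtsson \cite{BB1}; see also \cite{GKY}]
Are the functions $u_\varepsilon$ the only solutions of \eqref{KE} in $\PP$? Is there a constant $C$ such that
\begin{equation}
\label{MT}
\log \int_{\BB} e^{-u} \, dV \leq \frac{E(u)}{(n+1)^{n+1}} + C
\end{equation}
for all $u \in \PP$?
\end{problem}

Guedj, Kolev, and Yeganefar \cite{GKY} studied \eqref{KE} on strongly pseudoconvex domains, and proved uniqueness under a convexity assumption. \AA hag, Cegrell, Ko\l odziej, Pham, and Zeriahi \cite{ACKPZ} bounded the volume of a set in terms of its capacity, with the optimal exponential rate but an additional polynomial factor. An approach to Moser--Trudinger inequalities by PDE methods is given in \cite{WWZ}. To the best of our knowledge, the strongest result on \eqref{MT} is the following.

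\begin{theorem}[R.~Berman, B.~Berndtsson \cite{BB1}, \cite{BB2}]
The inequality \eqref{MT} holds for functions which are invariant under $z \mapsto e^{i\theta} z$. Without this assumption, it holds if the coefficient of $E(u)$ is replaced by any larger number, with $C$ depending on that number.
\end{theorem}

We answer both questions affirmatively. The main step is a theorem of Gidas--Ni--Nirenberg type, in which no invariance is assumed.

\begin{theorem}
\label{symmetry}
Let $f: (-\infty,0] \to (0,\infty)$ be a smooth function such that $\log f$ is concave. If $u \in \PP$ satisfies $\det(u_{i\bar j}) = f(u)$, then $u$ is radial.
\end{theorem}

\begin{corollary}
\label{uniqueness}
The equation \eqref{KE} has a solution in $\PP$ if and only if $0 < M < (n+1)^n$. The solution is unique, and is one of the functions $u_\varepsilon$.
\end{corollary}

Theorem \ref{symmetry} can serve as a substitute for symmetrization. This gives \eqref{MT}, including the optimal value of $C$.

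\begin{theorem}
\label{inequalities}
Let $u \in \mathcal{E}_1(\BB)$ be non-zero. Then
\begin{equation}
\label{sharp.MT}
\log \int_{\BB} e^{-u} \, dV \leq \frac{E(u)}{(n+1)^{n+1}} + \sum_{k=1}^n \frac{1}{k},
\end{equation}
and both constants are optimal. Moreover, for each $t>0$,
\begin{equation}
\label{distribution}
V(\{u \leq -t\}) \leq \exp \big( -n \, t^{1+\frac{1}{n}} \, E(u)^{-\frac{1}{n}} \big).
\end{equation}
\end{theorem}

Let $\Capa(K)$ be the Bedford--Taylor capacity of $K$ relative to $\BB$. This is the supremum of $\int_K (dd^c v)^n$ over all plurisubharmonic $v: \BB \to [-1,0]$. Our last result says that concentric balls have the least capacity among sets of given volume, and gives the sharp inequality of Brezis--Merle type.

\begin{corollary}
\label{capacity}
Every compact set $K \subset \BB$ satisfies
\[V(K) \leq \exp \big( -n \, \Capa(K)^{-\frac{1}{n}} \big),\]
with equality for balls centered at the origin. If $u$ belongs to Cegrell's class $\mathcal{F}(\BB)$ and has total mass $M = \int_{\BB} (dd^c u)^n < n^n$, then
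\[\int_{\BB} e^{-u} \, dV \leq \frac{n}{n - M^{1/n}},\]
with equality for $u = M^{1/n} \log |z|^2$.
\end{corollary}

The method comes from S.~Brendle's work on steady Ricci solitons \cite{Brendle}, which in turn draws on Robinson \cite{Robinson}. Brendle reads off a function $\psi$ from the Bryant soliton, so that $X = \nabla R + \psi(R) \nabla f$ vanishes there, and shows that a multiple of $X$ has a divergence of one sign on every three-dimensional steady gradient soliton. We carry out this construction in the K\"ahler metric $u_{i\bar j}$, with $X = \nabla |\nabla u|^2 - \psi \, \nabla u$. Here $\psi$ depends on two variables, and is read off from all radial solutions at once. Radial reference solutions were also used by Beig and Simon \cite{BS} for static stars. The boundary flux is assumed to vanish in \cite{Brendle}. In our setting it does not vanish, and we compare it with a Pohozaev identity, in the spirit of Weinberger \cite{Weinberger} and Lions \cite{Lions}. We do not know whether the concavity of $\log f$ is needed in Theorem \ref{symmetry}.

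\section{The main identities}

Let $u$ and $f$ be as in Theorem \ref{symmetry}. We define
\[\beta = -\frac{f'}{f}, \qquad F(t) = \int_t^0 f, \qquad G = \frac{F}{f}.\]
Thus $\beta' \geq 0$ and $G' = \beta G - 1$. On $\BB$, these functions are evaluated at $u$.

We work with the K\"ahler metric $g_{i\bar j} = u_{i\bar j}$. The Riemannian metric is scaled so that $\Delta v = g^{i\bar j} v_{i\bar j}$ and $\langle \nabla v, \nabla v' \rangle = \re(g^{i\bar j} v_i v'_{\bar j})$ for real functions $v,v'$. Put
\[u^i = g^{i\bar j} u_{\bar j}, \qquad Z = u^i \partial_i, \qquad W = |\nabla u|^2 = Z(u), \qquad m = z^i u_i.\]
Then $\Delta u = \Div Z = n$ and $Z(\bar m) = \bar m$. On $\partial \BB$, the function $m$ is half the outward Euclidean normal derivative of $u$, so it is real and positive there. The volume form of $g$ is a constant multiple of $f \, dV$. Hence, for every real or complex vector field $Y$,
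\begin{equation}
\label{stokes}
\int_{\BB} (\Div Y) \, f \, dV = n \int_{\partial \BB} \frac{f \, Y(u)}{m} \, dS.
\end{equation}

We begin with the behavior of $W$ along the boundary. Let $e_1,\ldots,e_{n-1}$ be a local frame of $T^{1,0} \partial \BB$ which is orthonormal for the standard Hermitian product $(\cdot,\cdot)$ on $\mathbb{C}^n$. On $\partial \BB$, we define
\[H = -m^{-2} \sum_p \bar e_p(m) \, e_p, \qquad \kappa = \frac{1}{m} + \frac{1}{n} \re \Div_S H,\]
where $\Div_S$ is the divergence on the round sphere.

\begin{proposition}
On $\partial \BB$, we have
\begin{equation}
\label{boundary}
fW = m^{n+1}, \qquad \langle \nabla W, \nabla u \rangle = (n+1+\beta W) \, W - n \kappa W^2.
\end{equation}
\end{proposition}

\textbf{Proof.}
On $\partial \BB$, we have $u_i = m \bar z^i$. Applying $\bar e_p$ gives
\begin{equation}
\label{levi}
u_{i\bar j} \, e_q^i \, \bar e_p^j = m \, \delta_{pq}, \qquad u_{i\bar j} \, z^i \, \bar e_p^j = \bar e_p(m).
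\end{equation}
The vector field $T = Z/W$ satisfies $T(u) = 1$ and is $g$-orthogonal to each $e_p$. By \eqref{levi}, this means that $T = z/m + H$ on $\partial \BB$. In the basis $T,e_1,\ldots,e_{n-1}$, the form $u_{i\bar j}$ is diagonal, with entries $1/W,m,\ldots,m$. The determinant of this basis has modulus $1/m$. Therefore $f/m^2 = m^{n-1}/W$, which is the first identity.

We next compute the trace $\partial_i T^i$ in the unitary basis $z,e_1,\ldots,e_{n-1}$. Let $\xi$ be the generator of the rotations $z \mapsto e^{i\theta} z$. Since $H$ has type $(1,0)$ and $(\partial_\xi H,z) = -(H,iz) = 0$, we have $\Div_S H = \sum_p (\partial_{e_p} H,e_p)$. Consequently,
\[\sum_p (\partial_{e_p} T,e_p) = \frac{n-1}{m} + \Div_S H.\]
Differentiating $T^i u_i = 1$ along $z^k \partial_k$ shows that the remaining diagonal entry is $(1-T(m))/m$. As $\im m$ vanishes on $\partial \BB$, its differential is a real multiple of $du$ there. Hence $\re T(m) = \re T(\bar m) = m/W$, and so
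\[\re \partial_i T^i = n\kappa - \frac{1}{W}.\]
We also have $\partial_i T^i = \Div T + \beta = n/W - Z(W)/W^2 + \beta$. Comparing real parts gives the second identity. \\

The following Pohozaev identity is known (cf. \cite{BB1}, \cite{Li}).

\begin{corollary}
We have
\begin{equation}
\label{pohozaev}
(n+1) \int_{\BB} F \, dV = \int_{\partial \BB} m^{n+1} \, dS.
\end{equation}
\end{corollary}

\textbf{Proof.}
Since $\Div(m \bar Z) = (n+1) m$, it follows from \eqref{stokes} and \eqref{boundary} that $(n+1) \int mf \, dV = n \int m^{n+1} \, dS$. Moreover, $mf = -z^i \partial_i F(u)$, so $\int mf \, dV = n \int F \, dV$. \\

To find the right vector field, consider a radial solution $\varphi(s)$, where $s = |z|^2$. The equation reads $(\varphi')^{n-1} (s\varphi')' = f(\varphi)$. Put
\begin{equation}
\label{radial.quantities}
\mu = s\varphi', \qquad w = |\nabla \varphi|^2 = \frac{\mu^{n+1}}{s^n f(\varphi)}, \qquad \eta = \frac{1}{\mu} - \frac{1}{w}.
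\end{equation}
With $t = \varphi$ as the independent variable, we have $\frac{d}{dt} \log s = 1/\mu$ and
\begin{equation}
\label{ode}
\frac{d\mu}{dt} = \frac{\mu}{w}, \qquad \frac{dw}{dt} = 1 + (\beta - n\eta) \, w, \qquad w \, \frac{d\eta}{dt} = \beta - (n+1) \eta.
\end{equation}
Accordingly, given a smooth function $\eta(t,w)$ on a relatively open subset of $(-\infty,0] \times (0,\infty)$, we define
\[\alpha = \beta - n\eta, \qquad \psi = 1 + \alpha w, \qquad D = \partial_t + \psi \, \partial_w.\]
For the rest of this section, we assume that
\begin{equation}
\label{transport}
w \, D\eta = \beta - (n+1) \eta.
\end{equation}
Functions of $(t,w)$ will be evaluated at $(u,W)$, wherever this makes sense. Let
\[X = \nabla W - \psi \, \nabla u, \qquad B_{ij} = \nabla_i \nabla_j u - \alpha \, u_i u_j.\]
For any function $h(t,w)$, the chain rule takes the form
\begin{equation}
\label{chain}
\nabla h = (Dh) \, \nabla u + h_w \, X.
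\end{equation}

\begin{proposition}
We have $|X|^2 \leq W |B|^2$ and
\begin{equation}
\label{div.X}
\Div X = |B|^2 + (\alpha - W \alpha_w) \, \langle X, \nabla u \rangle.
\end{equation}
\end{proposition}

\textbf{Proof.}
From $W_i = u^j \nabla_i \nabla_j u + u_i$, we get $X_i = B_{ij} u^j$. This implies the inequality, as well as
\[|\nabla_i \nabla_j u|^2 = |B|^2 + 2\alpha \, \langle X, \nabla u \rangle + \alpha^2 W^2.\]
The Ricci tensor of $g$ is $-(\log f(u))_{i\bar j} = \beta g_{i\bar j} + \beta' u_i u_{\bar j}$. Since $\Delta u$ is constant, the Bochner formula gives
\[\Delta W = |\nabla_i \nabla_j u|^2 + n + \beta W + \beta' W^2.\]
By \eqref{chain}, we conclude that
\begin{align*}
\Div X &= \Delta W - n\psi - W \, D\psi - \psi_w \, \langle X, \nabla u \rangle \\
&= |B|^2 + (\alpha - W \alpha_w) \, \langle X, \nabla u \rangle \\
&\quad + W \, (\alpha^2 W + \beta + \beta' W - n\alpha - D\psi).
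\end{align*}
By \eqref{transport}, we have $D\psi = \alpha + \alpha^2 w + \beta' w - n\beta + n(n+1) \eta$. So the last bracket equals $(n+1)(\beta - \alpha - n\eta) = 0$. \\

We now remove the term which is linear in $X$. Suppose that $1 + \eta w > 0$, and define
\[\tau = \frac{1}{1+\eta w}, \qquad \mu = w\tau, \qquad c = \frac{\mu}{n+1} + G\tau, \qquad a = \frac{\tau c}{n}.\]
This is consistent with \eqref{radial.quantities}, and $\tau = 1 - \mu\eta$.

\begin{proposition}
The vector field $Y = aX + c \, \nabla u$ satisfies
\begin{equation}
\label{div.Y}
\Div Y = nG + Q, \qquad Q = a \Big( |B|^2 - \frac{|X|^2}{W} \Big) + (wa)_w \, \frac{|X|^2}{W}.
\end{equation}
\end{proposition}

\textbf{Proof.}
Note that $Q = a |B|^2 + a_w |X|^2$. By \eqref{chain} and \eqref{div.X},
\[\Div Y = Q + (Da + \alpha a - W \alpha_w a + c_w) \, \langle X, \nabla u \rangle + nc + W \, Dc.\]
Equation \eqref{transport} gives $D(\eta w) = \alpha (1+\eta w)$. Hence $D\tau = -\alpha\tau$ and $D\mu = \tau$. Writing $\omega = G\eta - \frac{1}{n+1}$, we obtain $Dc = n\tau\omega$. Thus $nc + w \, Dc = nG$. Next, we have $\tau_w = -\tau^2 (\eta + w\eta_w)$ and
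\begin{equation}
\label{mu.w}
\mu_w = \tau^2 - \mu^2 \eta_w.
\end{equation}
It follows that
\[Da + \alpha a = \tau^2 \omega, \qquad -w \alpha_w a = \mu c \, \eta_w, \qquad c_w = -\tau^2 \omega - \mu c \, \eta_w.\]
These three terms add up to zero.

\section{Proof of Theorem \ref{symmetry}}

We first bound $W$ by an estimate of Modica type \cite{Modica}. It will guarantee that $(u,W)$ stays in the region swept out by the radial solutions.

\begin{lemma}
\label{modica}
We have $f(u) \, W \leq (n+1) \int_{\min u}^{u} f$ on $\overline{\BB}$.
\end{lemma}

\textbf{Proof.}
Let $P = fW + (n+1) F$. Suppose that $P$ attains its maximum at a point of $\partial \BB$. By \eqref{boundary}, the restriction of $m$ to $\partial \BB$ is maximal at that point. There we have $\Div_S H = -m^{-2} \sum_p e_p \bar e_p(m) \geq 0$, so $\kappa > 0$. But then \eqref{boundary} gives $\langle \nabla P, \nabla u \rangle = -n\kappa f W^2 < 0$. This is impossible, as $\nabla u$ points outward.

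The function $\eta = -1/w$ solves \eqref{transport}, and for this choice $X = \nabla P / f$. By \eqref{div.X}, the strong maximum principle applies to $P$ on $\{W>0\}$. So the maximum of $P$ is attained at some point where $W=0$. Hence $P \leq (n+1) F(\min u)$. \\

Let $t_0 = \min u - 1$. By cutting off $\beta'$, we can change $f$ on $(-\infty,\min u)$ so that $\beta$ remains non-decreasing and is equal to a constant $\beta_0$ on $(-\infty,t_0]$. We assume from now on that this has been done.

\begin{lemma}
\label{profile}
There is a smooth solution $\eta$ of \eqref{transport} which is defined at $(u(z),W(z))$ whenever $z \in \overline{\BB}$ and $W(z)>0$, and which satisfies
\[1 + \eta w > 0, \qquad \beta_0 \leq (n+1) \eta \leq \beta, \qquad \eta_w \leq 0.\]
\end{lemma}

\textbf{Proof.}
The radial solution with central value $\sigma < 0$ is determined by
\begin{equation}
\label{volterra}
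\varphi'(s) = \Big( \int_0^1 n \theta^{n-1} f(\varphi(\theta s)) \, d\theta \Big)^{\frac{1}{n}}, \qquad \varphi(0) = \sigma.
\end{equation}
By successive approximation, this problem has a unique solution, which is smooth in $(s,\sigma)$. As long as $\varphi \leq 0$, the derivative $\varphi'$ lies between two positive constants, so $\varphi$ reaches the value $0$. We may therefore regard the quantities \eqref{radial.quantities} as functions of $(t,\sigma)$, where $\sigma \leq t \leq 0$. They are smooth up to $t = \sigma$. For $\eta$, this holds because $\eta = ((\varphi')^n - f(\varphi))/(s (\varphi')^{n+1})$, and the numerator vanishes at $s=0$.

By \eqref{ode}, we have $\mu^{n+1} \eta = \int_\sigma^t \beta \, \mu^n \, d\mu$. Since $\beta$ is non-decreasing, it follows that $\beta_0 \leq (n+1) \eta \leq \beta$. In particular, $\partial_t \eta \geq 0$. Let $p = -\partial_\sigma w$ and $q = \partial_\sigma \eta$. Differentiating \eqref{ode} with respect to $\sigma$ yields
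\[\partial_t p = (\beta - n\eta) \, p + nwq, \qquad \partial_t (\mu^{n+1} q) = \frac{\mu^{n+1}}{w} \, p \, \partial_t \eta.\]
At $t=\sigma$, we have $w = 0$ and $\partial_t w = 1$, so $p=1$ and $\mu^{n+1} q = 0$ there. As long as $p>0$, the second equation gives $q \geq 0$, and then the first equation prevents $p$ from reaching zero. Thus $p>0$ and $q \geq 0$ everywhere.

Consequently, $(t,\sigma) \mapsto (t,w)$ is a diffeomorphism from $\{\sigma < t \leq 0\}$ onto a relatively open set $\{t \leq 0, \ 0 < w < w_\infty(t)\}$. As a function of $(t,w)$, the quantity $\eta$ satisfies \eqref{transport}. Moreover, $\eta_w = -q/p \leq 0$ and $1+\eta w = w/\mu > 0$.

It remains to show that $W < w_\infty(u)$. If $\beta_0 \geq 0$, then $\beta - n\eta \geq 0$. In this case $w \geq t - \sigma$, and $w_\infty = \infty$. If $\beta_0 < 0$ and $\sigma < t_0$, then $\partial_t \mu = 1 - \mu\eta \geq 1$ on $[\sigma,t_0]$. Hence $\mu \geq t_0 - \sigma$ on $[t_0,0]$. Since $\partial_t (fw) = (n+1) f - nfw/\mu$, we obtain
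\[f(t) \, w(t,\sigma) \geq (n+1) \, e^{-\frac{n |t_0|}{t_0-\sigma}} \int_{t_0}^t f\]
for $t \in [t_0,0]$. Letting $\sigma \to -\infty$ gives $f(t) \, w_\infty(t) \geq (n+1) \int_{t_0}^t f$. As $t_0 < \min u$, Lemma \ref{modica} completes the proof. \\

From now on, $\eta$ is the function in Lemma \ref{profile}.

\begin{proposition}
\label{sign}
We have $\mu_w > 0$ and $a>0$. Moreover, $(wa)_w > 0$ for $t<0$. In particular, $Q \geq 0$ in $\BB \cap \{W>0\}$.
\end{proposition}

\textbf{Proof.}
The first inequality follows from \eqref{mu.w}, and the second is clear. Since $\beta$ is non-decreasing,
\[\beta(t) F(t) \leq \int_t^0 \beta f = f(t) - f(0).\]
Hence $\beta G \leq 1$, and so $G\eta \leq \frac{1}{n+1}$. Now write
\[nwa = \mu c = G\mu + \mu^2 \Big( \frac{1}{n+1} - G\eta \Big).\]
The bracket is non-negative and non-decreasing in $w$. Therefore $n (wa)_w \geq G\mu_w > 0$ for $t<0$. \\

On $\partial \BB$, we have $W = m^{n+1}/f(0)$, so $m^n \mu^2$ is a function of $m$ alone. We denote this function by $\Theta(m)$. By Proposition \ref{sign}, $\Theta' > 0$.

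\begin{proposition}
\label{integral}
We have
\[(n+1) \int_{\{W>0\}} Q f \, dV + \int_{\partial \BB} \Big( n \, m^{n-1} (m-\mu)^2 + \Theta'(m) \, m^2 \, (H,H) \Big) \, dS = 0.\]
\end{proposition}

\textbf{Proof.}
We treat the critical points of $u$ as in \cite{Brendle}. Let $\chi$ be a smooth non-decreasing function which equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$, and apply \eqref{stokes} to $\chi(W/\varepsilon) \, Y$. Since $\eta$ is bounded, the functions $a$, $c$, and $\psi$ are bounded where $W$ is small. Moreover, $|\nabla W| \leq C \sqrt{W}$. So the error term $\varepsilon^{-1} \chi'(W/\varepsilon) \, \langle Y, \nabla W \rangle$ is uniformly bounded. It is supported in $\{\varepsilon \leq W \leq 2\varepsilon\}$, whose measure tends to $0$ with $\varepsilon$. The set $\{W=0\}$ has measure zero, because the Hessian of $u$ vanishes nowhere. Using \eqref{div.Y} and monotone convergence, we arrive at
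\begin{equation}
\label{flux}
n \int_{\BB} F \, dV + \int_{\{W>0\}} Q f \, dV = n \int_{\partial \BB} \frac{f \, \langle Y, \nabla u \rangle}{m} \, dS.
\end{equation}

On $\partial \BB$, we have $G=0$, so $c = \frac{\mu}{n+1}$. Since $\psi = n+1+\beta w - nw/\mu$, the identity \eqref{boundary} gives $\langle X, \nabla u \rangle = nW^2 (1/\mu - \kappa)$. Hence $\langle Y, \nabla u \rangle = cW (2 - \mu\kappa)$, and
\begin{align*}
(n+1) \, \frac{f \, \langle Y, \nabla u \rangle}{m} &= m^n \, (2\mu - \mu^2 \kappa) \\
&= m^{n+1} - m^{n-1} (m-\mu)^2 - \frac{1}{n} \, \Theta(m) \re \Div_S H.
\end{align*}
Since $H(m) = -m^2 (H,H)$, integration by parts on the sphere gives
\[\int_{\partial \BB} \Theta(m) \Div_S H \, dS = \int_{\partial \BB} \Theta'(m) \, m^2 \, (H,H) \, dS.\]
We insert these formulas into \eqref{flux}. By \eqref{pohozaev}, the integrals of $F$ and $m^{n+1}$ cancel. \\

We can now finish the proof of Theorem \ref{symmetry}. Each term in Proposition \ref{integral} is non-negative, so each vanishes. Thus $X=0$ and $B=0$ on $\{W>0\}$, while $\mu = m$ and $H=0$ on $\partial \BB$.

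By \eqref{chain}, we have $\nabla \tau = -\alpha\tau \, \nabla u$. Hence $\nabla_j (\tau u_i) = \tau B_{ij} = 0$, which means that the vector field $\tau Z$ is holomorphic on $\{W>0\}$. It extends continuously by zero to $\{W=0\}$. By Rad\'o's theorem, it is holomorphic in $\BB$. On $\partial \BB$, we have $\tau Z = \mu \, (z/m + H) = z$. Consequently, $\tau Z = z^i \partial_i$ everywhere.

It follows that $W>0$ away from the origin, and that $z^i u_i = \mu(u,W)$ is real. So $\xi(u) = 0$, and hence $\xi(m) = 0$. Together with $H=0$, this shows that $m$ is constant on $\partial \BB$. Finally, along each ray from the origin, we have
\[s \, \frac{du}{ds} = \mu(u,W), \qquad s \, \frac{dW}{ds} = \mu(u,W) \, \psi(u,W).\]
The values $u=0$ and $W = m^{n+1}/f(0)$ at $s=1$ are the same for all rays. Therefore $u$ is radial. \\

To deduce Corollary \ref{uniqueness}, note that a solution of \eqref{KE} satisfies $\det(u_{i\bar j}) = \lambda e^{-u}$ for some $\lambda>0$, so it is radial. Let $\sigma = u(0)$, and define $\varepsilon$ by $(n+1)^n \varepsilon^{-n} e^\sigma = \lambda$. Then $\sigma + (n+1) \log(1+s/\varepsilon)$ solves \eqref{volterra}, so $u = u_\varepsilon$. The map $\varepsilon \mapsto (\frac{n+1}{1+\varepsilon})^n$ is a bijection from $(0,\infty)$ onto $(0,(n+1)^n)$.

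\section{Proof of Theorem \ref{inequalities}}

We will use the standard inequality
\begin{equation}
\label{convex}
E(u) - E(v) \geq (n+1) \int_{\BB} (v-u) \, (dd^c v)^n
\end{equation}
for $u,v \in \mathcal{E}_1(\BB)$. Integration by parts, which is valid in this class \cite{Cegrell}, shows that the left side equals $\sum_{j=0}^n \int (v-u) \, (dd^c u)^j \wedge (dd^c v)^{n-j}$, and that the summands are non-decreasing in $j$.

\begin{proposition}
\label{reduction}
Let $f$ be as in Theorem \ref{symmetry}, and let $F(t) = \int_t^0 f$. Given $u_0 \in \PP$ and $\delta>0$, there is a radial function $v \in \PP$ such that
\[E(v) \leq E(u_0) + \delta, \qquad \int_{\BB} F(v) \, dV \geq \int_{\BB} F(u_0) \, dV - \delta.\]
\end{proposition}

\textbf{Proof.}
We use a variant of the iteration in \cite{GKY}. We may assume that $f$ is bounded. Indeed, we can replace $f$ by $f e^{-\chi}$, where $\chi \geq 0$ is smooth and convex, vanishes on the range of $u_0$, and grows quadratically at $-\infty$. This decreases $F$ and does not change $F(u_0)$.

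Let $E_0 = E(u_0)$ and $\varepsilon \in (0,1)$. Choose a smooth convex function $\Psi$ such that $\Psi(E_0) = 0$, $\Psi' = \varepsilon$ on $(-\infty,E_0]$, and $\Psi' = 1/\varepsilon$ on $[E_0+\varepsilon,\infty)$. Put
\[I(u) = \int_{\BB} F(u) \, dV - \frac{\Psi(E(u))}{n+1}.\]
Fix $A$ such that $A^n \geq \varepsilon^{-1} \sup f$ and $u_0 \geq A (|z|^2-1)$, and let $\Lambda = 1 + \sup_{[-A,0]} |\beta|$. We define $u_{k+1} \in \PP$ inductively by
\begin{equation}
\label{iteration}
\det \big( (u_{k+1})_{i\bar j} \big) = \lambda_k \, f(u_k) \, e^{\Lambda (u_{k+1}-u_k)}, \qquad \lambda_k \, \Psi'(E(u_{k+1})) = 1.
\end{equation}
To see that this is possible, recall from \cite{CKNS} that the equation $\det(v_{i\bar j}) = \Phi(z,v)$ has a unique solution in $\PP$ if $\Phi$ is smooth, positive, and non-decreasing in $v$. So the first equation can be solved for each $\lambda_k \in [\varepsilon,1/\varepsilon]$. By the maximum principle, the solution depends continuously on $\lambda_k$ in the uniform norm. By \eqref{convex}, its energy is continuous in $\lambda_k$ as well. The intermediate value theorem then provides a value $\lambda_k \in [\varepsilon,1/\varepsilon]$ for which the second equation holds.

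We claim that the sequence $u_k$ is bounded in $C^{2,\gamma}(\overline{\BB})$ for some $\gamma>0$. In the following four steps, $v = u_{k+1}$, $h = \log \det(v_{i\bar j})$, and $L = v^{i\bar j} \partial_i \partial_{\bar j}$. Norms are Euclidean, and constants do not depend on $k$.

\textit{Step 1.} By induction, $u_k \geq A(|z|^2-1)$ for all $k$. Indeed, at a negative minimum of $v - A(|z|^2-1)$ we would have $e^h \geq A^n$ and $v < u_k$, contradicting \eqref{iteration}. It follows that $|h| \leq C$. Hence $L |z|^2 \geq c_0 > 0$ and, by comparison, $v \leq C^{-1} (|z|^2-1)$. So $m = z^i v_i$ satisfies $C^{-1} \leq m \leq A$ on $\partial \BB$. We put $K = 8\Lambda/c_0$.

\textit{Step 2.} We bound the gradient, following B\l ocki \cite{Blocki}. Let $N = |\partial v|^2$. Applying the Cauchy--Schwarz inequality to $\sum_p v_{pi} v_{\bar p} = N_i - \sum_p v_p v_{i\bar p}$ gives
\[N \sum_p v^{i\bar j} v_{pi} v_{\bar p \bar j} \geq v^{i\bar j} N_i N_{\bar j} - 2 \re \sum_p N_p v_{\bar p}.\]
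Therefore,
\[L \log N \geq \frac{2}{N} \re \sum_p h_p v_{\bar p} - \frac{2}{N^2} \re \sum_p N_p v_{\bar p}.\]
We have $\partial h = \Lambda \, \partial v - (\Lambda + \beta(u_k)) \, \partial u_k$. At an interior maximum of $\log N + K|z|^2$, we have $|\partial N| \leq KN$, and we obtain
\[K c_0 \, |\partial v| \leq 4\Lambda \, |\partial u_k| + 2K.\]
Since $|\partial v| \leq A$ on $\partial \BB$, the numbers $M_k = \sup e^{K|z|^2/2} |\partial u_k|$ satisfy $M_{k+1} \leq \frac{1}{2} M_k + C$. Thus $|\partial v| + |\partial h| \leq C$.

\textit{Step 3.} Let $\zeta$ be an infinitesimal unitary rotation. Then $L(\zeta v) = \zeta h$ is bounded, and $\zeta v = 0$ on $\partial \BB$. The maximum principle gives $|\zeta v| \leq C (1-|z|^2)$, so $|\zeta m| \leq C$ on $\partial \BB$. Now consider the matrix of $v_{i\bar j}$ in the basis $z,e_1,\ldots,e_{n-1}$ at a boundary point. The identities \eqref{levi} hold for every function in $\PP$, so all entries except the first diagonal one are bounded. The remaining entry is bounded as well, since
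\[e^h = m^{n-1} \Big( v_{i\bar j} z^i \bar z^j - \frac{1}{m} \sum_p |e_p(m)|^2 \Big).\]

\textit{Step 4.} Let $\Delta_0 = \sum_i \partial_i \partial_{\bar i}$. The Aubin--Yau inequality for a flat background metric reads $L \log \Delta_0 v \geq \Delta_0 h / \Delta_0 v$. By Step 2, $\Delta_0 h \geq -2\Lambda \, \Delta_0 u_k - C$. At an interior maximum of $\log \Delta_0 v + K|z|^2$, we therefore have
\[K c_0 \, \Delta_0 v \leq 2\Lambda \, \Delta_0 u_k + C.\]
Using Step 3 and arguing as in Step 2, we obtain $\Delta_0 v \leq C$. So the eigenvalues of $(v_{i\bar j})$ lie between two positive constants. Consequently (cf. \cite{Wang}), $v$ solves the uniformly elliptic Bellman equation
\[\inf_b \, b^{i\bar j} v_{i\bar j} = n \, e^{h/n},\]
where $b$ ranges over a fixed compact set of positive Hermitian matrices with determinant $1$. For such an equation with zero boundary values, Safonov's theorem \cite{Safonov} bounds the $C^{2,\gamma}(\overline{\BB})$-norm of the solution by the $C^\gamma$-norm of the right side, for some $\gamma \in (0,1)$. This proves the claim.

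We next show that $I(u_k)$ is non-decreasing. Let $d_k = u_{k+1} - u_k$. The convexity of $\Psi$, together with \eqref{convex} and \eqref{iteration}, gives
\begin{align*}
I(u_{k+1}) - I(u_k) &\geq \int_{\BB} \Big( d_k \, f(u_k) \, e^{\Lambda d_k} - \int_{u_k}^{u_{k+1}} f \Big) \, dV \\
&\geq \int_{\BB} f(u_k) \, e^{(\Lambda-1) d_k} \, (e^{d_k}-1) \, d_k \, dV \geq C^{-1} \int_{\BB} d_k^2 \, dV.
\end{align*}
Here we have used that $|\beta| \leq \Lambda - 1$ on $[-A,0]$. As $I(u_k)$ is bounded, $d_k \to 0$ in $L^2$. So a subsequence of $u_k$ converges in $C^2(\overline{\BB})$ to a solution $v$ of $\det(v_{i\bar j}) = \lambda f(v)$, where $\lambda>0$ and $I(v) \geq I(u_0)$. By Schauder theory, $v \in \PP$. By Theorem \ref{symmetry}, $v$ is radial.

Since $\Psi \geq -\varepsilon E_0$ on $[0,\infty)$, we have $\int F(v) \, dV \geq \int F(u_0) \, dV - \varepsilon E_0$. Applying \eqref{convex} to $v$ and $|z|^2-1$ shows that $(n+1) \int |v| \, dV \leq E(v)+1$. As $I(v) \geq 0$, it follows that
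\[\frac{E(v) - E_0 - \varepsilon}{\varepsilon} \leq \Psi(E(v)) \leq (E(v)+1) \sup f.\]
Thus $v$ has the required properties if $\varepsilon$ is small enough. \\

The radial case of \eqref{sharp.MT} is a lemma of Carleson and Chang \cite{CC}. We include a short proof.

\begin{lemma}
\label{radial}
The inequalities \eqref{sharp.MT} and \eqref{distribution} hold for radial $u \in \PP$.
\end{lemma}

\textbf{Proof.}
Write $u = -y(r)$, where $e^{-r} = |z|^{2n}$. Then $y$ is increasing and bounded, $y(0)=0$, and
\[E(u) = n^n \int_0^\infty (y')^{n+1} \, dr, \qquad \int_{\BB} e^{-u} \, dV = \int_0^\infty e^{y-r} \, dr.\]
If $y(r) = t$, then $V(\{u \leq -t\}) = e^{-r}$, and H\"older's inequality gives $t^{n+1} \leq (r/n)^n E(u)$. This proves \eqref{distribution}.

Define $x(r) \in [0,1)$ by $1-x(r) = e^{y(r)-r} / \int_r^\infty e^{y(\rho)-\rho} \, d\rho$. Then $x \to 0$ as $r \to \infty$, and $y' - x = -x'/(1-x)$. By Young's inequality,
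\[\frac{n^n \, (y')^{n+1}}{(n+1)^{n+1}} \geq x^n \, (y'-x) = -\frac{x^n x'}{1-x}.\]
Integrating over $r$, we obtain
\[\frac{E(u)}{(n+1)^{n+1}} \geq -\log(1-x(0)) - \sum_{k=1}^n \frac{x(0)^k}{k}.\]
Since $1-x(0) = (\int e^{-u} \, dV)^{-1}$, this proves \eqref{sharp.MT}. \\

We can now finish the proof of Theorem \ref{inequalities}. Suppose first that $u \in \PP$. Then \eqref{sharp.MT} follows from Lemma \ref{radial} and Proposition \ref{reduction}, applied with $f(t) = e^{-t}$.

To prove \eqref{distribution}, let $0<t'<t$ and $\delta>0$. Let $f$ be a Gaussian probability density which gives mass at least $1-\delta$ to the interval $[-t,-t']$. Then $\log f$ is concave, $0 \leq F \leq 1$, $F(-t) \geq 1-\delta$, and $F(-t') \leq \delta$. With $v$ as in Proposition \ref{reduction}, we obtain
\begin{align*}
(1-\delta) \, V(\{u \leq -t\}) &\leq V(\{v \leq -t'\}) + 2\delta \\
&\leq \exp \big( -n \, (t')^{1+\frac{1}{n}} \, (E(u)+\delta)^{-\frac{1}{n}} \big) + 2\delta.
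\end{align*}
Letting $\delta \to 0$ and $t' \to t$ gives \eqref{distribution}.

Now let $u \in \mathcal{E}_1(\BB)$. Let $A$ be large, let $\delta = A^{-n-1}$, and put
\[v = \widetilde{\max} \big\{ u * \rho - \delta, \ A(|z|^2-1) \big\} + \delta \, (|z|^2-1).\]
Here, $\rho$ is a radial mollifier with sufficiently small support, and $\widetilde{\max}$ is a regularized maximum which agrees with the maximum when the arguments differ by more than $\delta/2$. Then $v \in \PP$ and $v \geq u - 2\delta$. Near $\partial \BB$, we have $v = (A+\delta)(|z|^2-1)$, so $(dd^c v)^n$ has total mass $(A+\delta)^n$. By \eqref{convex},
\[E(v) \leq E(u) + 2(n+1) \, \delta \, (A+\delta)^n.\]
As $A \to \infty$, the error term tends to $0$ and $v \to u$ pointwise. By Fatou's lemma and the continuity of the bound \eqref{distribution} in $t$, both inequalities hold for $u$.

Finally, a direct calculation gives $\int e^{-u_\varepsilon} \, dV = 1 + 1/\varepsilon$ and
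\[\frac{E(u_\varepsilon)}{(n+1)^{n+1}} = \log \Big( 1 + \frac{1}{\varepsilon} \Big) - \sum_{k=1}^n \frac{1}{k \, (1+\varepsilon)^k}.\]
Letting $\varepsilon \to 0$ shows that neither constant in \eqref{sharp.MT} can be lowered. \\

It remains to deduce Corollary \ref{capacity}. We may assume that $V(K)>0$. By \cite{BT}, the relative extremal function of $K$ has energy $\Capa(K)$, and equals $-1$ almost everywhere on $K$. So the first inequality is \eqref{distribution} with $t=1$. The ball $\{|z|^2 \leq s\}$ has volume $s^n$ and capacity $(-\log s)^{-n}$, which gives equality.

If $u \in \mathcal{F}(\BB)$ has mass $M>0$, then $\Capa(\{u<-t\}) \leq M t^{-n}$ by \cite{CKZ}. Applying the first inequality to compact subsets of $\{u<-t\}$, we obtain $V(\{u<-t\}) \leq \exp(-nt M^{-1/n})$. Hence
\[\int_{\BB} e^{-u} \, dV = 1 + \int_0^\infty e^t \, V(\{u<-t\}) \, dt \leq \frac{n}{n-M^{1/n}}.\]
For $u = M^{1/n} \log |z|^2$, equality holds at each step.

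\end{document}
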